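\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{definition}
\numberwithin{equation}{subsection}
\newtheorem*{prob}{Problem}
\newtheorem*{theo}{Theorem}
\swapnumbers
\newtheorem{Defn}[equation]{Definition}
\newtheorem{Remark}[equation]{Remark}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\t{\mathfrak t}
\def\s{\mathfrak s}
\def\u{\mathfrak u}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\maj}{maj}

\begin{document}
\title{On the Standard Bases and the Quantum Fourier Transform\\ of Finite General Linear Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
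\maketitle

\begin{abstract}
Let $G=GL_n(q)$, with unitriangular subgroup $U$. Every irreducible complex $G$-module, and in particular every unipotent Specht module, has an orthonormal standard basis obtained from its $U$-module structure. It is indexed by tableaux and triangular matrices. For the symmetric groups, Young's orthogonal form writes the action on such a basis as a short product of elementary matrices. In this paper we prove a counterpart for $G$. Up to an error $\varepsilon$, the action of any element on any irreducible module is a product of elementary unitary operators whose number is polynomial in $n$, $\log q$ and $\log(1/\varepsilon)$. The same holds for the base change from the group elements to the standard matrix coefficients. Thus $GL_n(q)$ has a quantum Fourier transform of polynomial size, uniformly in $n$ and $q$. The general bound known before was $q^{O(n)}$.
\end{abstract}

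\section{Introduction}
Let $\F_q$ be a finite field, $G_n=GL_n(q)$, and $U_n$ the group of upper unitriangular matrices in $G_n$. All modules in this paper are complex and finite dimensional, and carry an invariant inner product, linear in the second variable.

Young's description of the irreducible modules of the symmetric group has two parts. The first is a basis indexed by standard tableaux. The second is the orthogonal form, in which a Coxeter generator acts by blocks of size at most two. So every permutation acts as a product of at most $n^2$ very simple matrices, although the dimension may be exponential in $n$.

For $G_n$, James \cite{Ja} constructed the unipotent Specht modules, and Dipper and James \cite{DJ} asked for a standard basis. For two-part partitions one was found by Brandt, Dipper, James and Lyle \cite{BDJL}. Guo \cite{Guo} derived it from the restriction to $U_n$, using bases of Fourier type. Recently Andrews \cite{An} gave an explicit basis for all partitions.

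We are concerned with the second part of Young's theory. Sparse matrices are not to be expected: already for $n=2$ the Weyl element acts on a Fourier basis by a dense matrix of Kloosterman sums. One can still ask for a short product of unitary operators, each involving only two bits of the index, with auxiliary bits allowed. Such a product is a quantum circuit. The strongest form of the question concerns all irreducible modules at once.

\begin{prob}
Is the Fourier transform of $G_n$ given by a quantum circuit of size polynomial in $\log|G_n|$?
\end{prob}

For the symmetric groups Beals \cite{Be} deduced this from Young's orthogonal form. The method sums over the cosets in a tower of subgroups. In $G_n$ the indices are exponentially large, and Moore, Rockmore and Russell \cite{MRR} obtained in this way circuits of size $q^{O(n)}$. The case $n=2$ is treated in \cite{BPSGO}. To our knowledge the problem was open for every fixed $n\geqslant3$ and for every fixed $q$. We solve it in general.

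\begin{theo}
The irreducible $G_n$-modules $S^\lambda$ have orthonormal standard bases $(v_a)$ such that the maps
\[
\ket g\mapsto\sum_{\lambda,a,b}\sqrt{\frac{\dim S^\lambda}{|G_n|}}\,\ip{v_a}{gv_b}\,\ket{\lambda,a,b},
\qquad
\ket{\lambda,g,b}\mapsto\sum_a\ip{v_a}{gv_b}\,\ket{\lambda,g,a}
\]
are approximated within $\varepsilon$, in operator norm, by quantum circuits of size polynomial in $n$, $\log q$ and $\log(1/\varepsilon)$.
\end{theo}

This is proved in \ref{main} and \ref{form}. What we obtain is a factorization of the representing matrices, not a closed formula for their entries.

The proof never lists cosets. Its starting point is that one layer of the $U_n$-module structure of $S^\lambda$ fills at least a fraction $(3n)^{-2}$ of the module. This allows us to pass from a vector to its Whittaker function, and from the Bessel function of a module to its character. The character reveals $\lambda$ through abelian Fourier transforms. Moreover, a vector can be moved to the Whittaker vector as soon as its Whittaker function can be written down. We connect all standard basis vectors by such moves and by dual Knuth moves in Hecke algebras.

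Several ingredients are known. The layers are those of Zelevinsky \cite{Ze} and James \cite{Ja}, and for unipotent modules our index set is that of \cite{An}. Bessel functions of $G_n$ go back to Gelfand \cite{Ge}. Comparing them with characters through the mirabolic subgroup is in the spirit of Jacquet and Zagier \cite{JZ}. The first step of \ref{model} is that of generalized phase estimation \cite{Har}, and the last step of \ref{main} follows Kitaev's treatment of cyclic groups \cite{Ki}.

The following notation is in force from here on. We embed $G_m$ in the upper left corner of $G_n$. For a composition $\alpha$ of $n$, let $G_\alpha=G_{\alpha_1}\times\dots\times G_{\alpha_r}$ be the block diagonal subgroup and $N_\alpha\leqslant U_n$ the corresponding unipotent radical. Fix a nontrivial character $\theta$ of $(\F_q,+)$. For $u\in U_n$ put $\psi_\alpha(u)=\theta(\sum u_{j-1,j})$, summed over those $j$ for which $j-1$ and $j$ lie in the same block. Write $V_\alpha$ for the $\psi_\alpha$-eigenspace of a module $V$, and $\psi=\psi_{(n)}$. The elements of $V_{(n)}$ are the {\bf Whittaker vectors}.

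A cuspidal irreducible module $\rho$ of $G_d$ corresponds to a Frobenius orbit of $d$ distinct characters of $\F_{q^d}^\times$. We put $d(\rho)=d$ and $Q_\rho=q^d$. A {\bf multipartition} is a family $\lambda=(\lambda_\rho)$ of partitions, of size $|\lambda|=\sum d(\rho)|\lambda_\rho|$. The boxes of $\lambda_\rho$ are called $\rho$-boxes. The {\bf content} of a box is its column index minus its row index. A {\bf vertical strip} is a difference of multipartitions with at most one box in each row of each component. We shall use the following classical results freely.

\begin{theo}[see \cite{Gr}, {\cite[Ch.~IV]{Mac}}, \cite{Ze}]
The irreducible $G_n$-modules $S^\lambda$ are indexed by the multipartitions of size $n$, in such a way that the following holds.
\begin{itemize}
\item[(1)] With $h$ running through the hook lengths of $\lambda_\rho$,
\[
\dim S^\lambda=\delta(\lambda)\prod_{i=1}^n(q^i-1),\qquad
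\delta(\lambda)=\prod_\rho\frac{Q_\rho^{\sum_i(i-1)\lambda_{\rho,i}}}{\prod_h(Q_\rho^h-1)}.
\]
\item[(2)] Harish-Chandra induction, written $\circ$, and its adjoint $V\mapsto V^{N_\alpha}$ obey the Littlewood--Richardson rule in each component.
\item[(3)] $S^\lambda$ has a nonzero Whittaker vector if and only if every $\lambda_\rho$ has at most one column. This vector is unique up to a scalar.
\end{itemize}
\end{theo}

In case (3) we call $\lambda$ {\bf generic}. The unipotent Specht modules are those $S^\lambda$ for which only the trivial module of $G_1$ has boxes.

\section{$U$-module structure of $S^\lambda$}
This section contains the representation theory. We define the basis and prove that certain explicit vectors have large inner products.

\subsection{The standard basis}
Let $A_j\cong\F_q^{j-1}$ consist of the elements of $U_n$ whose off-diagonal entries lie in column $j$. Its characters are $a\mapsto\theta(l\cdot a)$ with $l\in\F_q^{j-1}$. For $l\ne0$ define $h_l\in G_{j-1}$ as follows: if $l_i$ is the last nonzero coordinate of $l$, delete row $i$ of the identity matrix and append $l$ as last row. Put $h_0=1$.

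\begin{Defn}
{\bf Column reduction} on a $G_n$-module $V$ is the following process. For $j=n,n-1,\dots,1$ in turn, decompose into eigenspaces of $A_j$, and on the eigenspace belonging to $l$ apply $h_l$. The vectors $l$ which occur form the columns of a strictly upper triangular matrix $L$. Let $h_L$ be the product of the matrices applied, and let $\alpha(L)$ be the composition of $n$ whose blocks begin at the zero columns of $L$.
\end{Defn}

\begin{Lemma}\label{reduction}
We have an orthogonal decomposition $V=\bigoplus_L h_L^{-1}V_{\alpha(L)}$, where $L$ runs through all strictly upper triangular matrices.
\end{Lemma}
\begin{proof}
For $l\ne0$, the matrix $h_l$ maps the $l$-eigenspace of $A_j$ onto the eigenspace of the character $u\mapsto\theta(u_{j-1,j})$. This character and the trivial one are fixed by $A_i$ and $G_{i-1}$ for all $i<j$. So each step respects the eigenspaces reached in the earlier steps. At the end we arrive at the $\psi_{\alpha(L)}$-eigenspace of $U_n=A_1\cdots A_n$.
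\end{proof}

\begin{Defn}
A {\bf $\lambda$-chain} $\t$ is a sequence $\emptyset=\lambda^0\subset\lambda^1\subset\dots\subset\lambda^r=\lambda$ whose differences are nonempty vertical strips. Its {\bf type} is the composition with parts $|\lambda^i|-|\lambda^{i-1}|$. If every strip is a single box, $\t$ is a {\bf standard tableau}. We say that a vector has {\bf label} $\mu$ if it lies in the $S^\mu$-isotypic component for $G_{|\mu|}$.
\end{Defn}

Let $V^{(k)}$ be the space of Whittaker vectors of the block $G_k$ in $V^{N_{(n-k,k)}}$. It is a $G_{n-k}$-module. For $V=S^\lambda$, Pieri's rule gives
\begin{equation}\label{pieri}
V^{(k)}\cong\bigoplus S^\mu\qquad(\lambda/\mu\text{ a vertical strip},\ |\mu|=n-k).
\end{equation}
This sum is multiplicity free. Iterating, we see that $V_\alpha$ is an orthogonal sum of lines $\C w_\t$, one for each $\lambda$-chain $\t$ of type $\alpha$. The line $\C w_\t$ consists of the vectors in $V_\alpha$ having all the labels $\lambda^i$. For the $i$-th block of $G_\alpha$, the vector $w_\t$ is a Whittaker vector of the generic module which has as many $\rho$-boxes as the $i$-th strip, for every $\rho$. We take $w_\t$ of norm one. Its phase will be chosen in \ref{main}.

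\begin{Defn}\label{basis}
The {\bf standard basis} of $S^\lambda$ consists of the vectors $v_a=h_L^{-1}w_\t$, where $a=(L,\t)$, the matrix $L$ is strictly upper triangular, and $\t$ is a $\lambda$-chain of type $\alpha(L)$. It is orthonormal by \ref{reduction}.
\end{Defn}

\begin{Remark}
Let $S^\lambda$ be unipotent. Adding the boxes of each strip from top to bottom turns a chain into a standard tableau $\s$. The pairs $(L,\t)$ lying over $\s$ correspond to the matrices $L$ whose column $i+1$ vanishes unless $i+1$ lies in a lower row of $\s$ than $i$. So there are $q^{\maj(\s)}$ of them, as in \cite{An}.
\end{Remark}

\subsection{The top layer}
Let $V[k]$ be the sum of those summands in \ref{reduction} for which the last part of $\alpha(L)$ is $k$. It is an orthogonal sum of $\prod_{i=n-k+1}^{n-1}(q^i-1)$ translates of $V^{(k)}$, indexed by the last $k-1$ columns of $L$.

Let $\lambda^-$ be obtained from $\lambda$ by removing the last box of every row. By (\ref{pieri}), the largest $k$ with $S^\lambda[k]\neq0$ is $k(\lambda)=|\lambda|-|\lambda^-|$, and for this $k$ we have $(S^\lambda)^{(k)}\cong S^{\lambda^-}$. We write $w^\lambda$ for the vector of the chain $\dots\subset\lambda^{--}\subset\lambda^-\subset\lambda$, and $\alpha(\lambda)$ for its type. For generic $\lambda$ it is the Whittaker vector.

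\begin{Lemma}\label{top}
Put $\pi(\lambda)=\prod_\rho\prod_h(1-Q_\rho^{-h})$, where $h$ runs through the hook lengths of the first column of $\lambda_\rho$. Then $\delta(\lambda^-)=q^n\pi(\lambda)\delta(\lambda)$, and
\[
\frac{\dim S^\lambda[k(\lambda)]}{\dim S^\lambda}\geqslant\pi(\lambda)\geqslant\frac1{9n^2}.
\]
If only one $\lambda_\rho$ is nonempty, then $\pi(\lambda)\geqslant1/4$.
\end{Lemma}
\begin{proof}
The hook lengths of $\lambda_\rho^-$ are those of $\lambda_\rho$ outside the first column. If $\lambda_\rho$ has $\ell$ rows, the hook lengths in the first column add up to $|\lambda_\rho|+\binom\ell2$, and the exponent in the numerator of $\delta$ drops by $\binom\ell2$. This gives the first formula. The quotient of dimensions is therefore $q^n\pi(\lambda)/(q^n-1)$.

The hook lengths in a column are distinct. For $0<t\leqslant1/2$, the pentagonal number theorem gives $\prod_{j\geqslant1}(1-t^j)\geqslant1-t-t^2\geqslant(1-t)^2$. So $\rho$ contributes a factor at least $(1-Q_\rho^{-1})^2\geqslant1/4$. There are at most $(q^d-1)/d$ cuspidal modules of $G_d$, and together they contribute at least $\exp(-2/d)$. The product over $d\leqslant n$ is at least $(3n)^{-2}$.
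\end{proof}

\subsection{Matrix coefficients supported on one cell}
For a finite group $H$ we give $L^2(H)$ the inner product $|H|^{-1}\sum\overline{f(h)}f'(h)$. For $x,y$ in an irreducible module $V$ put
\[
c_{x,y}(h)=\sqrt{\dim V}\,\ip{x}{hy}.
\]
Left translation acts on $x$ and right translation acts on $y$, so $\bar x\otimes y\mapsto c_{x,y}$ embeds $\overline V\otimes V$ isometrically in $L^2(H)$. We call $J_\lambda=c_{w^\lambda,w^\lambda}$ the {\bf Bessel function} of $S^\lambda$. It does not depend on the phase of $w^\lambda$.

To an element $z=\sum z_hh$ of $\C H$ we attach the function $h\mapsto\overline{z_h}$. Its inner product with $c_{x,y}$ has modulus $|\ip{x}{zy}|$, up to a factor depending only on $V$. In particular the projection onto a line $\C x$ corresponds to a multiple of $c_{x,x}$.

Let $x$ be a permutation matrix which permutes the blocks of a composition $\alpha$, keeping the order inside each block, and let $xG_\alpha x^{-1}=G_\beta$. Every element of the cell $N_\beta xG_\alpha N_\alpha$ is uniquely a product $u'xgu$ with $u'\in N_\beta\cap xN_\alpha^{\rm tr}x^{-1}$, $g\in G_\alpha$ and $u\in N_\alpha$.

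\begin{Defn}
For $f\in L^2(G_\alpha)$, let $\Ext_xf$ vanish outside this cell and have the value $Cf(g)$ at $u'xgu$. If $x$ reverses the order of the blocks, define $\Ext^\psi f$ in the same way with the value $C\psi(u')f(g)$. The constant $C>0$ is chosen to make these maps isometries.
\end{Defn}

The next lemma is the finite form of the Jacquet integral.

\begin{Lemma}\label{jacquet}
Let $\sigma_1,\dots,\sigma_r$ be generic, and let $\sigma$ be the generic multipartition obtained by adding their column lengths. Let $\t$ be the $\sigma$-chain whose strips have the column lengths of $\sigma_1,\dots,\sigma_r$. Then $\Ext^\psi(J_{\sigma_1}\otimes\dots\otimes J_{\sigma_r})$ equals $c_{w^\sigma,w_\t}$ up to a phase.
\end{Lemma}
\begin{proof}
Call this function $f$. It satisfies $f(ug)=\psi(u)f(g)$ for $u\in N_\beta$ by definition, and for $u\in U_n\cap G_\beta$ because the Bessel functions do. Hence $f=\sum_\tau c_{w^\tau,y_\tau}$ with $\tau$ generic and $y_\tau\in S^\tau$. Under right translation, $f$ is a $\psi_\alpha$-eigenvector and is $S^{\sigma_i}$-isotypic for the $i$-th block. The same then holds for each $y_\tau$. This forces $y_\tau=0$ for $\tau\neq\sigma$, and $y_\sigma\in\C w_\t$.
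\end{proof}

\subsection{The Hecke algebra}\label{hecke}
Fix $\rho$ and put $d=d(\rho)$, $Q=Q_\rho$ and $t=1/Q\leqslant1/2$. We identify a partition with the multipartition having it as its only component, at $\rho$. Let $e\in\C G_{md}$ be the idempotent which projects a module $V$ orthogonally onto the vectors of $V_{(d,\dots,d)}$ that are $\rho$-isotypic for all $m$ blocks. We regard $x\in\mathfrak S_m$ as a block permutation matrix.

We recall the following facts \cite{HL,BDK}. The algebra $e\C G_{md}e$ is the Hecke algebra of $\mathfrak S_m$, with relations $(T_i-Q)(T_i+1)=0$, and $T_x$ is a real multiple of $exe$. We have $T_x^*=T_{x^{-1}}$, and the $T_x$ are orthogonal with $\|T_x\|^2=Q^{\ell(x)}\|e\|^2$. This description is compatible with Levi subgroups. For $\lambda\vdash m$, the space $eS^\lambda$ is the irreducible module labelled by $\lambda$, where $T_i=-1$ for $\lambda=(1^m)$. If $w_0$ is the longest element, then $T_{w_0}^2$ acts on it by the scalar $Q^{\binom m2+c(\lambda)}$, where $c(\lambda)$ is the sum of the contents \cite[9.2.2]{GP}.

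\begin{Lemma}\label{column}
Let $\lambda\vdash m$ have first column $\sigma$, and put $\mu=\lambda^-$. Let $x$ exchange the two blocks of sizes $|\mu|$ and $|\sigma|$. Then the $S^\lambda$-isotypic component of $\Ext_x(J_\mu\otimes J_\sigma)$, for right translation, has squared norm at least $1/4$.
\end{Lemma}
\begin{proof}
Let $\mu$ have $a$ boxes and $\sigma$ have $b$ boxes. The map $\Ext_x$ is equivariant for the Levi subgroup on both sides. By Schur's lemma we may therefore replace $J_\mu\otimes J_\sigma$ by any matrix coefficient of $S^\mu\otimes S^\sigma$ of norm one. Thus we may consider $T_xE/\|T_xE\|$, where $E$ is a self-adjoint primitive idempotent of type $(\mu,\sigma)$ in the subalgebra belonging to $\mathfrak S_a\times\mathfrak S_b$.

Since $x$ is a shortest coset representative, $\|T_xE\|^2=Q^{ab}\|E\|^2$. Let $w_1$ be the longest element of $\mathfrak S_a\times\mathfrak S_b$. Then $T_{w_0}=T_xT_{w_1}$, so $T_x^*T_x=T_{w_0}^2T_{w_1}^{-2}$. As $c(\lambda)-c(\mu)-c(\sigma)=a$, this element acts on the line $ES^\lambda$ by $Q^{ab+a}$. The $\lambda$-component of $E$ carries the fraction $\dim S^\lambda/\dim(S^\mu\circ S^\sigma)$ of $\|E\|^2$. By \ref{top}, the squared norm in question is
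\[
Q^a\frac{\delta(\lambda)}{\delta(\mu)\delta(\sigma)}=\frac{\pi(\sigma)}{\pi(\lambda)}\geqslant\frac14.\qedhere
\]
\end{proof}

Now let $\lambda$ be any multipartition. Suppose that two consecutive strips of a chain $\t$ are single $\rho$-boxes, of contents $c$ and $c'$ in this order. They determine a diagonal block $G_{2d}$. Let $p$ be its central idempotent belonging to the partition $(1,1)$. Then $p$ preserves the span of $w_\t$ and $w_{\t'}$, where $\t'$ is obtained by exchanging the two boxes, and $w_{\t'}=0$ if $\t'$ is not a chain. Moreover
\begin{equation}\label{hoefsmit}
\ip{w_\t}{pw_\t}=\frac{F(c-c')}{1+t},\qquad F(j)=\frac{1-t^{j+1}}{1-t^j}.
\end{equation}
If $\lambda$ has only $\rho$-boxes, then $T_i=Q-(Q+1)p$ and this is the orthogonal form of Hoefsmit and Wenzl \cite{Ho,We}. The general case reduces to it. Indeed, by Mackey's formula, induction with a module having no $\rho$-boxes commutes with the Harish-Chandra restrictions which remove $\rho$-boxes.

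We note that $F(j)+F(-j)=1+t$, that $F(j)\geqslant1$ for $j>0$, and that $F(-1)=0$. If $\t'$ is a chain, then $j=|c-c'|\geqslant2$ and $p$ has rank one on the span. Since $F(-j)=t(1-t^{j-1})/(1-t^j)$, we get
\begin{equation}\label{offdiag}
|\ip{w_{\t'}}{pw_\t}|^2=\frac{F(j)F(-j)}{(1+t)^2}\geqslant\frac{t(1-t)}{(1+t)^2}.
\end{equation}
This entry is very small when $Q$ is large. For that reason we shall move three boxes at a time.

Given three consecutive strips which are single $\rho$-boxes, let $p$ belong to the first two and $p'$ to the last two. On the plane $eS^{(2,1)}$ both have rank one. Choose unit vectors $x_1\in\im p$ and $x_2\in\ker p$ in this plane.

\begin{Lemma}\label{plane}
In $eS^{(2,1)}$ the following holds.
\begin{itemize}
\item[(1)] $\|p'x_2\|^2=\|(1-p')x_1\|^2\geqslant2/3$.
\item[(2)] The operators $(1-p)p'p$ and $(1-p')pp'$ have the same norm $\kappa$, and $0<\kappa\leqslant\sqrt t/(1+t)$.
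\item[(3)] The inner product of $\Ext_{s_1s_2}(J_\rho\otimes J_\rho\otimes J_\rho)$ with $c_{x_2,x_1}$ has modulus at least $1/2$.
\end{itemize}
\end{Lemma}
\begin{proof}
By (\ref{hoefsmit}) both numbers in (1) equal $F(2)/(1+t)$. Both norms in (2) are the product of the sine and the cosine of the angle between $\im p$ and $\im p'$. By (\ref{offdiag}), $\kappa^2=t(1+t+t^2)/(1+t)^4$.

The function in (3) corresponds to a multiple of $T_1T_2$. The elements $T_1T_2$ and $T_2T_1$ are orthogonal and have equal norms. Their difference vanishes on the two one-dimensional modules, and it has zero diagonal in the basis $x_1,x_2$, since $T_1$ is diagonal. So the two off-diagonal entries of $T_1T_2$ carry at least half of its squared norm. Finally $|\ip{x_2}{T_1T_2x_1}|=Q\,|\ip{x_1}{T_1T_2x_2}|$.
\end{proof}

A {\bf dual Knuth move} on three such boxes exchanges the first two or the last two, provided that the content of the remaining box lies between their contents.

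\begin{Lemma}\label{knuth}
Let $\t,\t'$ differ by a dual Knuth move. Let $P'\in\{p,p'\}$ belong to the exchanged boxes, and let $P$ be the other idempotent. Put $K=\kappa^{-1}(1-P)P'P$. After interchanging $\t$ and $\t'$ if necessary, $|\ip{w_{\t'}}{Kw_\t}|\geqslant1/4$.
\end{Lemma}
\begin{proof}
The differences of contents in (\ref{hoefsmit}) for $P$ have opposite signs in $\t$ and $\t'$. So we may assume that $\ip{w_\t}{Pw_\t}$ and $\ip{w_{\t'}}{(1-P)w_{\t'}}$ are both at least $1/(1+t)$. Since $\mathfrak S_3$ acts freely on the orderings of three boxes, only one term contributes to the matrix product:
\[
\ip{w_{\t'}}{(1-P)P'Pw_\t}=\ip{w_{\t'}}{(1-P)w_{\t'}}\,\ip{w_{\t'}}{P'w_\t}\,\ip{w_\t}{Pw_\t}.
\]
By (\ref{offdiag}) and \ref{plane}(2), the entry of $K$ has modulus at least $\sqrt{1-t}/(1+t)^2>1/4$.
\end{proof}

Next we compare a strip with its single boxes. Choose a strip of a chain $\t$, and number its boxes $1,\dots,k$ so that, for each $\rho$, the $\rho$-boxes are consecutive and run from top to bottom. Let $\u$ be the chain in which these boxes are added one at a time, and let $\beta$ be its type. The boxes $1,\dots,j$ determine a diagonal block. Let $\Pi_j$ be the sum of the central idempotents of its generic modules. Let $Y_j$ consist of the vectors in $(S^\lambda)_\beta$ which
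\begin{itemize}
\item are fixed by $\Pi_j$,
\item are isotypic of the same cuspidal type as $w_\u$ for the block of each box $1,\dots,j$, and
\item have the labels of $\u$, apart from the $j-1$ labels between these boxes.
\end{itemize}

\begin{Lemma}\label{strip}
Each $Y_j$ is a line, and $Y_1=\C w_\u$. Unit vectors in $Y_{j-1}$ and $Y_j$ have an inner product of modulus at least $1/\sqrt2$.
\end{Lemma}
\begin{proof}
By Pieri's rule the generic module of the block occurs once, given the outer labels. It has just one standard tableau with the prescribed order of cuspidal modules. So $Y_j$ is a line, and it contains $\Pi_jw_\u$.

Harish-Chandra restriction of a generic module has only generic constituents. Hence $\Pi_j\Pi_{j-1}w_\u=\Pi_jw_\u$, and a unit vector $y\in Y_j$ is fixed by every idempotent $p$ inside the block. The vector $y$ is a combination of the $w_{\u'}$, where $\u'$ arises by reordering, for each $\rho$, the $\rho$-boxes among $1,\dots,j$. These chains are connected by adjacent exchanges. By (\ref{hoefsmit}), one exchange multiplies $|\ip{w_{\u'}}{y}|^2$ by $F(c'-c)/F(c-c')$. Therefore $|\ip{w_{\u'}}{y}|^2$ is proportional to the product, over all $\rho$, of the numbers
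\[
\frac{\prod_{a<b}F(c_a-c_b)}{\prod_{i=1}^m(1+t+\dots+t^{i-1})}.
\]
Here $t=1/Q_\rho$, and $c_1,\dots,c_m$ are the contents of the $\rho$-boxes in the order of $\u'$.

These numbers add up to $1$ over all $m!$ orders, by \cite[III (1.4)]{Mac} with variables $t^{-c_a}$. They vanish for orders which do not give chains, as $F(-1)=0$. So the constant of proportionality is $1$. For $\u$ itself the contents decrease, and all factors $F$ are at least $1$. Since $\|\Pi_jw_\u\|=|\ip{w_\u}{y}|$, we obtain $\|\Pi_jw_\u\|^2\geqslant\frac12\|\Pi_{j-1}w_\u\|^2$. This is the assertion.
\end{proof}

\subsection{Characters of generic modules}
Let $1\leqslant D\leqslant n$. A basis of $\F_{q^D}$ embeds $H=\F_{q^D}^\times\times G_{n-D}$ in $G_n$. Let $\Omega$ be the set of $(z,g')\in H$ such that $z$ has degree $D$ over $\F_q$ and is not an eigenvalue of $g'$. We call $D$ {\bf large for $n$} if $q^{D/2}\geqslant400n^2$. In that case, for each $g'$, the proportion of $z$ with $(z,g')\notin\Omega$ is at most
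\begin{equation}\label{bad}
\frac{2q^{D/2}+n}{q^D-1}\leqslant\frac1{100n^2}.
\end{equation}

Every character $\xi$ of $\F_{q^D}^\times$ is obtained, through the norm, from the orbit of a unique cuspidal module $\rho$ with $d(\rho)\mid D$. Let $\sigma$ be generic of size $n$, with column lengths $m_\rho$ and character $\chi_\sigma$. Let $\Theta_D(\sigma)$ be the set of those $\xi$ for which $m_\rho\geqslant D/d(\rho)$. It has at most $n$ elements.

\begin{Lemma}\label{green}
On $\Omega$, the character $\chi_\sigma$ agrees with a function $f_\sigma=\sum_{\xi\in\Theta_D(\sigma)}\xi\otimes\chi_\xi$ on $H$, where each $\chi_\xi$ is, up to sign, an irreducible character of $G_{n-D}$. If $D$ is large for $n$, then $\|f_\sigma-1_\Omega f_\sigma\|\leqslant1/10$.
\end{Lemma}
\begin{proof}
We use Green's formula in the form of \cite[IV.4, IV.6]{Mac}. There a class function is a polynomial in power sums $p_k(f)$ attached to irreducible polynomials $f$. Its value at $(z,g')\in\Omega$ is found by differentiating with respect to $p_1(f)$, for the minimal polynomial $f$ of $z$, and evaluating at $g'$.

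The character $\chi_\sigma$ is the product of the complete symmetric functions $h_{m_\rho}$ in the dual power sums $p_k(\rho)$. The derivative of $p_k(\rho)$ vanishes unless $kd(\rho)=D$. In that case it is $\pm k\sum\xi(z)$, summed over the $\xi$ belonging to $\rho$. Since $k\,\partial h_m/\partial p_k=h_{m-k}$, the first claim follows.

The mean of $(\sum_\xi|\chi_\xi(g')|)^2$ over $g'$ is at most $n^2$. So the second claim follows from (\ref{bad}).
\end{proof}

\section{The Fourier transform of $G_n$}
We turn the estimates of Section 2 into circuits.

\subsection{Circuits}
Finite objects are encoded by bit strings, and $f\in L^2(H)$ is identified with $|H|^{-1/2}\sum f(h)\ket h$. An isometry, possibly defined only on a subspace, is {\bf efficient} if it is approximated within any $\varepsilon$, in operator norm, by a circuit of size polynomial in $n$, $\log q$ and $\log(1/\varepsilon)$. Auxiliary qubits start and end at zero, up to this error. The isometry itself must not depend on $\varepsilon$. A vector $v$ can be {\bf prepared} if $\ket0\mapsto v$ is efficient. A subspace with orthogonal projection $\Pi$ can be {\bf tested} if $v\mapsto\Pi v\otimes\ket0+(1-\Pi)v\otimes\ket1$ is efficient.

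We fix models and primitive elements of the fields $\F_{q^d}$ for $d\leqslant3n+40$. They are needed in any case to name the cuspidal modules, and they can be found in quantum polynomial time \cite{Sh}. Given these data, all our circuits are computed in polynomial time from their parameters, such as $\lambda$ or a chain. So the parameters may also be read from control registers. Subroutines will be nested only to bounded depth. Hence it suffices to run each of them with error $\varepsilon$ divided by a polynomial, and we do not mention this again.

We use the following standard tools; see \cite{NC}.
\begin{itemize}
\item[(Q1)] A bijection is efficient if it and its inverse are computable in polynomial time with bounded error. This covers linear algebra, roots of polynomials, and discrete logarithms \cite{Sh}. The uniform superposition over $G_m$ can be prepared. By Gaussian elimination, $\Ext_x$ and $\Ext^\psi$ are efficient.
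\item[(Q2)] The Fourier transforms of $\F_q^j$ and of $\F_{q^D}^\times$ are efficient \cite{Ki,Sh}.
\item[(Q3)] A procedure using measurements can be run as a unitary circuit, and then backwards. If it gives a certain answer with probability at least $2/3$ in each run, the error can be reduced by majority vote, the answer copied, and the computation undone.
\item[(Q4)] {\bf Amplification} \cite[Theorem 26]{GSLW}. Let $\Pi,\Pi'$ be orthogonal projections, $A$ a unitary operator and $\gamma>0$. There is a circuit using $A^{\pm1}$ and the tests for $\Pi,\Pi'$ only $O(\gamma^{-1}\log(1/\varepsilon))$ times, with the following property. If $\Pi x=x$ and $\Pi A^*\Pi'Ax=s^2x$ with $s\geqslant\gamma$, it maps $x$ to $s^{-1}\Pi'Ax$ within $\varepsilon\|x\|$.
\end{itemize}

A {\bf $G_m$-circuit} has an additional register holding a $G_m$-module $V$, which it uses only through the gate $\ket g\otimes v\mapsto\ket g\otimes gv$. Statements about an abstract module will always refer to such circuits. They preserve isotypic components and act trivially on multiplicity spaces. So an error bound valid for all irreducible modules is valid for all modules.

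A $G_m$-circuit can be run in any diagonal block of $G_n$. Its complex conjugate performs the corresponding operation on $\overline V$. For left or right translation on $L^2(G_n)$ the additional gate is matrix multiplication, and we obtain an ordinary circuit.

By (Q2), column reduction is efficient, with $L$ recorded in a register. In particular $V[k]$ and $V_\alpha$ can be tested. So can the space of $G_m$-invariant vectors: act with the uniform superposition over $G_m$, record whether the control register is still uniform, and undo the action.

\subsection{The Whittaker model}
For an inner product space $W$ put $\omega_W=(\dim W)^{-1/2}\sum_b\bar b\otimes b$, summed over an orthonormal basis. In this subsection $V=S^\lambda$ and $w=w^\lambda$. The circuits depend on $\lambda$ only through $\alpha(\lambda)$.

\begin{Lemma}\label{disentangle}
Given the two actions of $G_n$ on $\overline V\otimes V$, the map $\omega_V\mapsto\bar w\otimes w$ is efficient.
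\end{Lemma}
\begin{proof}
Let $k=k(\lambda)$ and $W=V^{(k)}$. The line $\C\omega_V$ is the space of invariants of the diagonal action, so it can be tested. The projection of $\omega_V$ to $\overline V\otimes V[k]$ is $s\,\omega_{V[k]}$, where $s\geqslant1/(3n)$ by \ref{top}. Thus (Q4), with $A=1$, maps $\omega_V$ to $\omega_{V[k]}$.

The latter vector is the normalized sum of the vectors $\omega_{h^{-1}W}$, one for each choice of $k-1$ nonzero columns. Perform the first $k-1$ steps of column reduction on the second factor, and apply the same matrices $h_l$ to the first factor. We obtain $\omega_W$, tensored with the uniform superposition of all choices of columns. We erase this superposition. Now $W\cong S^{\lambda^-}$ is irreducible for $G_{n-k}$, and we repeat the process in $\overline W\otimes W$. After at most $n$ rounds we reach $\bar w\otimes w$.
\end{proof}

\begin{Prop}\label{model}
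The following maps on $V$ are efficient:
\[
(1)\ \ v\mapsto c_{w,v}\otimes w,\qquad(2)\ \ v\mapsto J_\lambda\otimes v,\qquad(3)\ \ v\mapsto\chi_\lambda\otimes v.
\]
Here $\chi_\lambda\in L^2(G_n)$ is the character of $V$.
\end{Prop}
\begin{proof}
Acting with the uniform superposition over $G_n$ turns $v$ into
\[
|G_n|^{-1/2}\sum_g\ket g\otimes gv=(\dim V)^{-1/2}\sum_bc_{b,v}\otimes b.
\]
For left translation on the first factor and the given action on the second, this is a copy of $\omega_V$. So \ref{disentangle} gives (1).

For (2), apply (1) twice to the module register, obtaining $c_{w,v}\otimes c_{w,w}\otimes w$. Then undo (1) on the first and last factors.

For (3), apply \ref{disentangle} backwards to the two translation actions on $J_\lambda$. The result is $(\dim V)^{-1/2}\sum_bc_{b,b}=\chi_\lambda$.
\end{proof}

Thus a single vector of $S^\lambda$ supplies as many copies of $J_\lambda$ and $\chi_\lambda$ as we wish, and is not changed in the process.

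\subsection{Recognizing $S^\lambda$}
In the next three lemmas we allow measurements. The procedures take polynomial time. ``With high probability'' means that the probability of failure can be made exponentially small.

\begin{Lemma}\label{reset}
Given a vector in an unknown module $S^\lambda$, we can find $\alpha(\lambda)$ and leave the register in the state $w^\lambda$, with high probability.
\end{Lemma}
\begin{proof}
Apply a uniformly random element of $G_n$, and perform column reduction until the first zero column is observed. By Schur's lemma this takes $k$ steps with probability $\dim V[k]/\dim V$, whatever the initial state was. The register is then in $V^{(k)}$. By \ref{top}, the largest value seen in polynomially many trials is $k(\lambda)$ with high probability. Repeat until it is seen again. The register now lies in $S^{\lambda^-}$, and we continue with $G_{n-k(\lambda)}$.
\end{proof}

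We need an operator $B:L^2(G_n)\to L^2(H)$, where $H=\F_{q^D}^\times\times G_{n-D}$. Let $X$ be a set of representatives for $G_n/H$, chosen by means of echelon forms. The map
\[
(x,z,g')\mapsto\big(x(z,g')x^{-1},\,z\big)
\]
is a bijection from $X\times\Omega$ onto the set of pairs $(g,z)$ in which $z\in\F_{q^D}$ is a simple eigenvalue of $g$ of degree $D$. Indeed, such a pair determines a $g$-stable splitting of $\F_q^n$, together with the structure of an $\F_{q^D}$-line on the first summand, and this determines $xH$. Both directions are computed by linear algebra.

Define $B$ as follows. Adjoin the uniform superposition of $j\in\{1,\dots,n\}$. Declare failure if $g$ has fewer than $j$ such eigenvalues. Otherwise replace $j$ by the $j$-th of them, pass to $(x,z,g')$, and project the register $x$ onto the uniform superposition. This superposition can be prepared, since $G_n=XH$. So $B$ is the branch of an efficient unitary operator in which no failure is declared, and running the circuit backwards gives $B^*$ in the same sense. For a class function $\chi$ we have
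\begin{equation}\label{B}
B\chi=n^{-1/2}\,1_\Omega\,\chi|_H.
\end{equation}

\begin{Lemma}\label{sample}
Let $D\leqslant n$ be large for $n$. Given a vector in an unknown generic $G_n$-module $S^\sigma$, we can find $\Theta_D(\sigma)$ with high probability.
\end{Lemma}
\begin{proof}
We know that $\alpha(\sigma)=(n)$. Produce $\chi_\sigma$ by \ref{model}, apply $B$, apply the Fourier transform of $\F_{q^D}^\times$, and measure. By (\ref{B}) and \ref{green}, a character $\xi$ is observed with probability at least $0.81/n$ if $\xi\in\Theta_D(\sigma)$, and at most $0.01/n$ otherwise. A first series of trials gives a list containing $\Theta_D(\sigma)$. A second series decides, for each member of the list, which case holds.
\end{proof}

\begin{Lemma}\label{seed}
Let $\rho$ be given, and suppose that $D=kd(\rho)$ is large for $D$. Let $\tau$ consist of a column of $k$ $\rho$-boxes. We can produce a register holding a generic $G_D$-module which is $S^\tau$ with probability at least $0.95$.
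\end{Lemma}
\begin{proof}
Take $n=D$, and let $\xi$ be a character of $H=\F_{q^D}^\times$ belonging to $\rho$. Apply $B^*$ to $\xi$. If this succeeds, apply \ref{reset} to right translation, and accept if the type found is $(D)$. Only generic modules can be accepted.

Since $H$ centralizes $z$, the operator $B$ is invariant under conjugation, and so $B^*\xi$ is a class function. Its component at a generic $\sigma$ therefore has squared norm $|\ip{1_\Omega\xi}{f_\sigma}|^2/D$. For $\sigma=\tau$ this is at least $0.81/D$ by \ref{green}. The other $f_\sigma$ are orthogonal to $\xi$ and to each other, and $\|f_\sigma\|^2\leqslant D$. So their total contribution is at most $\|\xi-1_\Omega\xi\|^2\leqslant0.01/D^2$, by (\ref{bad}). Repeating the experiment until it is accepted proves the lemma.
\end{proof}

\begin{Theorem}\label{recognize}
There is an efficient $G_n$-circuit which maps $v$ to $v\otimes\ket\lambda$ for every $\lambda$ and every $v\in S^\lambda$.
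\end{Theorem}
\begin{proof}
By (Q3) it suffices to find $\lambda$ with high probability. Apply \ref{reset}. The blocks of $G_{\alpha(\lambda)}$ act on $w^\lambda$ through generic modules, which list the columns of $\lambda$. So we may assume that $\lambda=\sigma$ is generic, and we must find its column lengths $m_\rho$.

Apply \ref{sample} for all $D\leqslant n$ which are large for $n$. This gives every $\rho$ such that $m_\rho>0$ and $d(\rho)$ is large for $n$, together with $m_\rho$.

The remaining $\rho$ with $d(\rho)\leqslant n$ satisfy $Q_\rho<(400n^2)^2$. There are only polynomially many, and we treat them one by one. Choose $k$ with $n+40\leqslant kd(\rho)\leqslant2n+40$, and put $N=n+kd(\rho)$. Then every $D\geqslant kd(\rho)$ is large for $N$. Produce the module $S^\tau$ of \ref{seed}, produce $J_\sigma$ and $J_\tau$ by \ref{model}, and form $\Ext^\psi(J_\sigma\otimes J_\tau)$. By \ref{jacquet} this vector lies in a generic $G_N$-module whose $\rho$-column has length $m_\rho+k$. We find this length from \ref{sample}, using the multiples $D\geqslant kd(\rho)$ of $d(\rho)$. So we obtain $m_\rho$ with probability at least $0.9$, and we repeat and take the majority.
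\end{proof}

Applying the theorem to diagonal blocks, we can test all the lines $\C w_\t$ and $Y_j$, as well as the images and kernels of $p$ and $p'$. Each is defined by commuting conditions on isotypic components inside a space $V_\alpha$.

\subsection{Constructing $S^\lambda$}

\begin{Prop}\label{create}
Given $\lambda$, the Bessel function $J_\lambda$ can be prepared.
\end{Prop}
\begin{proof}
It suffices to produce, with measurements and with high probability, some vector in the $S^\lambda$-isotypic component of $L^2(G_n)$ for right translation. For then we run this procedure as a unitary circuit, produce $J_\lambda$ by \ref{model}(2), and run the procedure backwards. This erases everything except $J_\lambda$, since \ref{model}(2) does not change its input.

First let the module be a cuspidal module $\rho$ of $G_d$. If $d$ is large for $d$, use \ref{seed}, check the result by \ref{recognize}, and repeat if necessary. The condition fails for only finitely many pairs $(q,d)$, and for these the group has bounded order.

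From a vector of $\rho$ we get copies of $J_\rho$. By \ref{jacquet} we then get a vector of $S^\sigma$ for every column $\sigma$ of $\rho$-boxes.

Next we build $\lambda_\rho$ by adding its columns, from the shortest to the longest. Suppose that we hold vectors of $S^\mu$ and $S^\sigma$, where $\sigma$ is the next column. Produce $J_\mu$ and $J_\sigma$, form the function of \ref{column}, and measure its label by \ref{recognize}. With probability at least $1/4$ we obtain the partition we want. Otherwise we try again. The vectors of $S^\mu$ and $S^\sigma$ are still available, so no earlier stage has to be repeated.

Finally apply $\Ext_1$ to $\bigotimes_\rho J_{\lambda_\rho}$. The result generates the Harish-Chandra induction of $\bigotimes_\rho S^{\lambda_\rho}$, which is $S^\lambda$.
\end{proof}

\subsection{Passing between basis vectors}

\begin{Defn}
Two lines in $S^\lambda$ are {\bf linked} if an efficient $G_n$-circuit maps one isometrically onto the other. We use the same word for vectors spanning them.
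\end{Defn}

Links can be reversed, and polynomially many links can be composed. They will come from two sources.

\begin{Lemma}\label{link}
Let $x,y$ be unit vectors in $S^\lambda$.
\begin{itemize}
\item[(1)] If $c_{w^\lambda,x}$ can be prepared up to a phase, then $x$ is linked to $w^\lambda$.
\item[(2)] Suppose that $\C x$ and $\C y$ can be tested. Let $K$ be the branch of an efficient $G_n$-circuit in which no failure is declared. If $|\ip{y}{Kx}|\geqslant1/4$, then $x$ is linked to $y$.
\end{itemize}
\end{Lemma}
\begin{proof}
For (1), apply \ref{model}(1) and run the preparation backwards on the first factor. For (2), apply (Q4) to the projections onto $x\otimes\ket0$ and $y\otimes\ket0$.
\end{proof}

\begin{Lemma}\label{split}
If $\sigma$ is generic, then $w_\s$ is linked to $w^\sigma$ for every standard $\sigma$-tableau $\s$. For arbitrary $\lambda$, every $w_\t$ is linked to the vector of a standard tableau.
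\end{Lemma}
\begin{proof}
By \ref{create} and \ref{jacquet} we can prepare $c_{w^\sigma,w_\s}$ up to a phase. So the first claim follows from \ref{link}(1).

For the second, consider a strip of $\t$ with $k$ boxes, numbered as in \ref{strip}. In the block of this strip, run the link from the Whittaker vector to the standard tableau with this order of cuspidal modules. The labels of $\t$, the conditions in the other blocks and the invariance under the unipotent radical are preserved. So $w_\t$ is carried to $Y_k$. By \ref{strip} and \ref{link}(2) with $K=1$, the lines $Y_k,Y_{k-1},\dots,Y_1=\C w_\u$ are linked in turn. Do this for every strip.
\end{proof}

\begin{Lemma}\label{four}
Let $\nu=(2,1)$ consist of $\rho$-boxes. The lines $\im p$, $\ker p$, $\im p'$ and $\ker p'$ of $eS^\nu$ are linked to one another.
\end{Lemma}
\begin{proof}
The type of $w^\nu$ is $(d,2d)$. The first part of \ref{split}, used in the second block, links $w^\nu$ to $\im p'$. By \ref{plane}(1) and \ref{link}(2), the line $\im p'$ is linked to $x_2$, and $\ker p'$ is linked to $x_1$. It remains to link $x_1$ to $w^\nu$.

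The function in \ref{plane}(3) can be prepared by \ref{create}. The line $\C c_{x_2,x_1}$ can be tested, using left and right translation. So (Q4) prepares $c_{x_2,x_1}$ up to a phase. Apply to left translation the conjugate of the link from $x_2$ to $w^\nu$. This prepares $c_{w^\nu,x_1}$ up to a phase, and \ref{link}(1) applies.
\end{proof}

\begin{Prop}\label{all}
For every $\lambda$-chain $\t$, the vector $w_\t$ is linked to $w^\lambda$.
\end{Prop}
\begin{proof}
By \ref{split} it suffices to link any two standard tableaux. We use two kinds of moves.

\medskip\noindent{\bf Case 1:} exchange of a $\rho$-box and the following $\rho'$-box, where $\rho\neq\rho'$. The block of these two boxes acts through the generic irreducible module $\rho\circ\rho'$. Its two standard tableaux are linked by \ref{split}. Running this link in the block performs the exchange.

\medskip\noindent{\bf Case 2:} a dual Knuth move on three consecutive $\rho$-boxes. Consider the operator $K$ of \ref{knuth} on the image of $e$ in the corresponding block $G_{3d}$. It vanishes on the components of type $(3)$ and $(1^3)$. On the component of type $(2,1)$ it vanishes on $\ker P$ and maps $\im P$ isometrically onto $\ker P$. So, up to a phase, $K$ is given by the following circuit. Test whether the block has type $(2,1)$ and $P=1$. If so, apply the link of \ref{four}, and otherwise declare failure. By \ref{knuth} and \ref{link}(2) the two tableaux are linked.

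\medskip
At most $n^2$ moves of the first kind sort the boxes according to a fixed order of the cuspidal modules. It remains to bring the standard tableau $\s$ of each $\lambda_\rho$ to a fixed one. Choose a tableau $\s_0$ of the same shape, and consider the permutation with insertion tableau $\s_0$ and recording tableau $\s$. Row insertion transforms it into the row word of $\s_0$ by at most $n^2$ Knuth relations. Each relation changes the recording tableau by a dual Knuth move \cite{Hai}. This sequence of moves is computed in polynomial time, and its end does not depend on $\s$.
\end{proof}

\subsection{The Fourier transform and the orthogonal form}

\begin{Theorem}\label{main}
For a suitable choice of the phases of the vectors $w_\t$, the Fourier transform
\[
\ket g\longmapsto\sum_{\lambda,a,b}\sqrt{\frac{\dim S^\lambda}{|G_n|}}\,\ip{v_a}{gv_b}\,\ket{\lambda,a,b}
\]
with respect to the standard bases \ref{basis} is efficient.
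\end{Theorem}
\begin{proof}
Fix $w^\lambda$, and for the other chains define $w_\t$ to be its image under the link \ref{all}. Then $w^\lambda\mapsto v_a=h_L^{-1}w_\t$ is efficient for every index $a=(L,\t)$.

Given $\ket{\lambda,a,b}$, prepare $J_\lambda$ by \ref{create}. Apply the circuit for $b$ to right translation, and the conjugate of the circuit for $a$ to left translation. This gives
\begin{equation}\label{write}
\ket{\lambda,a,b}\longmapsto\ket{\lambda,a,b}\otimes c_{v_a,v_b}.
\end{equation}
The indices serve only as controls, so the error in operator norm is the largest error for a single triple.

Conversely, the indices can be read from $c_{v_a,v_b}$. For $b=(L,\t)$, column reduction for right translation records $L$ and turns $v_b$ into $w_\t$. Theorem \ref{recognize}, applied to the subgroups $G_m$ at the ends of the blocks of $\alpha(L)$, records $\t$ and $\lambda$. We then apply $h_L^{-1}$. The conjugate circuit for left translation records $a$. So
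\begin{equation}\label{read}
c_{v_a,v_b}\longmapsto\ket{\lambda,a,b}\otimes c_{v_a,v_b}
\end{equation}
is efficient on $L^2(G_n)$.

The map (\ref{write}), followed by the inverse of (\ref{read}), sends $\ket{\lambda,a,b}$ to
\[
c_{v_a,v_b}=\sum_g\sqrt{\dim S^\lambda/|G_n|}\;\ip{v_a}{gv_b}\,\ket g .
\]
The Fourier transform is the complex conjugate of the inverse of this map.
\end{proof}

\begin{Cor}\label{form}
The action of $G_n$ on the standard bases, that is the map $\ket{\lambda,g,b}\mapsto\sum_a\ip{v_a}{gv_b}\ket{\lambda,g,a}$, is efficient.
\end{Cor}
\begin{proof}
Adjoin the index $a_0$ of $w^\lambda$ and pass to $c_{v_{a_0},v_b}$. Translate on the right by $g$, pass back to indices, and erase $a_0$.
\end{proof}

We close by returning to the unipotent Specht modules. Let $B_n$ be the group of invertible upper triangular matrices. The $B_n$-fixed vectors of the irreducible modules are spanned by the $w_\s$, where $\s$ is a standard tableau of a partition $\lambda\vdash n$ at the trivial module of $G_1$. So the functions $c_{w_\s,v_a}$ form an orthonormal basis of the permutation module on complete flags, $L^2(B_n\backslash G_n)$. For fixed $\s$ they are the standard basis of a copy of $S^\lambda$.

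\begin{Cor}
The base change from complete flags to these standard bases of the unipotent Specht modules is efficient.
\end{Cor}
\begin{proof}
Represent a flag by a matrix in echelon form. By (Q1) we can replace it by the uniform superposition over its coset of $B_n$. Now apply the map $c_{v_a,v_b}\mapsto\ket{\lambda,a,b}$ constructed in the proof of \ref{main}.
\end{proof}

\end{document}
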